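\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem*{MainLemma}{The Main Lemma}
\newtheorem*{HittingLemma}{The Hitting Lemma}
\newtheorem*{ReedConjecture}{Reed's Conjecture}
\newtheorem*{ReedTheorem}{Reed's Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}

\theoremstyle{definition}
\newtheorem*{Notation}{Notation}
\newtheorem*{PartialColorings}{Partial Colorings}
\newtheorem*{Chains}{Chains}

\theoremstyle{remark}
\newtheorem*{observation}{Observation}

\newcommand{\wt}{\operatorname{wt}}

\title{On hitting large cliques and the asymptotic form of Reed's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rabern showed that when $\omega \geq \frac34(\Delta+1)$ some independent set meets all maximum cliques, and used this to constrain a minimum counterexample to Reed's conjecture. King weakened the hypothesis to $\omega > \frac23(\Delta+1)$. We strengthen both the lemma and its application. If $\omega - j > \frac{j+2}{j+3}(\Delta+1)$, then some independent set meets every maximal clique with at least $\omega - j$ vertices. With no hypothesis on $\omega$, we prove Reed's conjecture up to a lower order term: every graph satisfies $\chi \leq \frac{\omega+\Delta+1}{2} + O(\sqrt{\Delta\log\Delta})$. Consequently $\chi \leq \lceil (1-\varepsilon)(\Delta+1) + \varepsilon\omega \rceil$ holds for each $\varepsilon < \frac12$ once $\Delta$ is large. The constant $\frac12$ is optimal, and the previous record was $0.119$. We also prove King's local version of the conjecture asymptotically.
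\end{abstract}

\section{Introduction}

\begin{Notation}
Graphs are finite, simple and nonempty. We write $\chi$, $\omega$ and $\Delta$ for the chromatic number, clique number and maximum degree of the graph at hand. A vertex $v$ has neighborhood $N(v)$ and degree $d(v)$, and $\omega(v)$ is the size of a largest clique containing $v$. Logarithms are to base $2$.
\end{Notation}

Rabern \cite{Rabern} proved that a graph with $\omega \geq \frac34(\Delta+1)$ has an independent set meeting all of its maximum cliques. King \cite{King} reached the optimal hypothesis $\omega > \frac23(\Delta+1)$. Christofides, Edwards and King \cite{CEK} settled the case of equality. They also showed that there is no constant $c<1$ for which the \emph{maximal} cliques of size at least $c(\Delta+1)$ can always be hit. Our first result says that maximal cliques can be hit if the constant depends on their distance from $\omega$. King's theorem is the case $j=0$.

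\begin{HittingLemma}
Let $j \geq 0$ be an integer. A graph with $\omega - j > \frac{j+2}{j+3}(\Delta+1)$ has an independent set meeting every maximal clique with at least $\omega - j$ vertices.
\end{HittingLemma}

The constant here is $1 - \frac{1}{j+3}$, and we show that it cannot be taken below $1 - \frac{1}{j+5/2}$. The purpose of Rabern's lemma was to attack the following problem from \cite{Reed}.

\begin{ReedConjecture}
The inequality $\chi \leq \left\lceil \frac{\omega + \Delta + 1}{2}\right\rceil$ holds for all graphs.
\end{ReedConjecture}

\begin{observation}
A maximal independent set that meets all maximum cliques lowers $\omega+\Delta$ by at least two at the price of one color. This is why the results of Rabern and King restrict a minimum counterexample. They do not bound $\chi$ by themselves, since repeated deletion can push $\omega$ below $\frac23(\Delta+1)$, where such sets need not exist.
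\end{observation}

Our principal result gets past this barrier by choosing all of the independent sets together.

\begin{TheoremA}
For every graph,
\[\chi \leq \frac{\omega+\Delta+1}{2} + 18\sqrt{(\Delta+1)\log\frac{4(\Delta+1)}{\omega}}.\]
\end{TheoremA}

The error term is always $O(\sqrt{\Delta\log\Delta})$, and it is $O(\sqrt{\Delta})$ when $\omega$ is at least a fixed fraction of $\Delta$. We have not been able to remove it, so the exact conjecture remains open.

Progress on the conjecture for general graphs has been measured by the values of $\varepsilon$ for which
\begin{equation}\label{Epsilon}
\chi \leq \left\lceil (1-\varepsilon)(\Delta+1) + \varepsilon\omega \right\rceil
\end{equation}
is known when $\Delta$ is large. Reed \cite{Reed} obtained some $\varepsilon>0$, and King and Reed \cite{KingReed} gave a short proof of this using King's hitting theorem. Bonamy, Perrett and Postle \cite{BPP} reached $\frac1{26}$, and Delcourt and Postle \cite{DelcourtPostle} reached $\frac1{13}$. The best previous value that we know of is $0.119$, due to Hurley, de Joannis de Verclos and Kang \cite{HJK}. Theorem A gives the optimal constant when combined with the following result from \cite{Reed}.

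\begin{ReedTheorem}
Reed's conjecture holds for all graphs with $\Delta$ sufficiently large and $\omega \geq (1-10^{-8})\Delta$.
\end{ReedTheorem}

\begin{TheoremB}
For each $\varepsilon < \frac12$, every graph with $\Delta$ sufficiently large satisfies \eqref{Epsilon}. For each $\varepsilon > \frac12$ this is false.
\end{TheoremB}

King \cite{KingThesis} conjectured the stronger local bound $\chi \leq \max_v \left\lceil \frac{\omega(v)+d(v)+1}{2} \right\rceil$; see Kelly and Postle \cite{KellyPostle} for a local analogue of \eqref{Epsilon}. We obtain this bound asymptotically as well.

\begin{TheoremC}
For every graph with $\Delta \geq 2$,
\[\chi \leq \max_v \frac{\omega(v)+d(v)+1}{2} + 54\left(\Delta^2\log\Delta\right)^{1/3}.\]
\end{TheoremC}

Theorems A and C come from two choices of parameters in one statement.

\begin{MainLemma}
Let $G$ be a graph, let $k,m,s$ be positive integers and let $b,\rho$ be positive reals. Put $q(v) = \max\{\omega(v), b\}$. Suppose that
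\begin{enumerate}
\item[(a)] $2k \geq d(v) + (1+\rho)q(v) + s + 1$ for every vertex $v$,
\item[(b)] $mb \geq 12s\Delta$, and
\item[(c)] $m\sum_{\ell=1}^{s}(1+\rho)^\ell > 4\Delta$.
\end{enumerate}
Then $\chi(G) \leq k+2m$.
\end{MainLemma}

The proof is deterministic and self-contained. We color as many vertices as possible with $k$ colors, then move the uncolored vertices along recoloring paths until $2m$ further colors suffice for them. Three earlier ideas are involved. The paths consist of Rabern's lonely edges, and Lemma \ref{MergeLemma} is a relative of his Lonely Path Lemma \cite{Lonely}. Playing colors that appear once in a neighborhood against cliques is the mechanism behind Fajtlowicz's bound on the independence number \cite{Fajtlowicz} and the fractional version of Reed's conjecture \cite{MolloyAndReed}. The concluding lexicographic argument is modeled on Haxell's method for independent transversals \cite{Haxell95, Haxell}.

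\section{Proof of The Hitting Lemma}

We follow the plan of \cite{Rabern} and \cite{King}, which rests on lemmas of Hajnal \cite{Hajnal} and Kostochka \cite{Kostochka} about maximum cliques. The new step is to carry those two lemmas over to maximal cliques. We then apply King's transversal theorem \cite{King}, which is as follows.

\begin{lem}\label{KingLemma}
Let $t$ be a positive integer and let $H$ be a graph whose vertex set is partitioned into cliques $V_1,\ldots,V_r$. If, for each $i$, every vertex of $V_i$ has at most $\min\{t, |V_i|-t\}$ neighbors outside $V_i$, then some independent set of $H$ meets every $V_i$.
\end{lem}

\begin{proof}[Proof of The Hitting Lemma]
Put $n = \omega-j$ and $t = \Delta+1-n$, so that the hypothesis reads $n > (j+2)t$. Call a maximal clique \emph{large} if it has at least $n$ vertices. If $t=0$, the large cliques are components and the result is clear, so let $t \geq 1$.

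If large cliques $Q$ and $Q'$ meet, then $|Q \cup Q'| \leq \Delta+1$ and so $|Q - Q'| \leq t$. As $n>2t$, two large cliques that meet $Q$ also meet each other. So meeting is an equivalence relation on large cliques.

Fix an equivalence class $\mathcal{C}$ with union $D$. Choose $Q_0,\ldots,Q_r \in \mathcal{C}$ with union $D$, each containing a vertex that lies in none of the earlier ones. Let $F_i$ and $D_i$ be the intersection and the union of $Q_0,\ldots,Q_i$. For $i \geq 1$ the set $F_{i-1} \cup (Q_i \cap D_{i-1})$ is a clique, which gives
\[|F_{i-1}| + |Q_i| - \left(|D_i| - |D_{i-1}|\right) - |F_i| \leq n+j.\]
Thus $|F_i|+|D_i|$ starts at $2n$ or more and falls by at most $j$ in each step. Since $i \leq |D_i|-n$, we get
\begin{equation}\label{Core}
|F_i| \geq n - (j+1)\left(|D_i|-n\right).
\end{equation}
If $F_i \neq \emptyset$, then $|D_i| \leq n+t$ and \eqref{Core} gives $|F_i|>t$. For $i<r$ this forces $F_{i+1} \neq \emptyset$, because $F_i \subseteq Q_0$ and $|Q_0 - Q_{i+1}| \leq t$. By induction $F = F_r$ is nonempty. Each vertex of $F$ is adjacent to all other vertices of $D$, so by maximality every member of $\mathcal{C}$ contains $F$.

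Write $|D| = n+e$, where $0 \leq e \leq t$. A vertex of $F$ has at most $t-e$ neighbors outside $D$, and by \eqref{Core},
\[|F|-t \geq n-t-(j+1)e > (j+1)(t-e) \geq t-e.\]
Different classes have disjoint unions. Hence Lemma \ref{KingLemma} applies to the subgraph induced by the sets $F$ of all the classes, and the independent set it gives meets every large clique.
\end{proof}

\begin{observation}
The constant cannot be taken below $\frac{2j+3}{2j+5}$. Fix $f \geq 1$. A \emph{block} consists of a clique $A$, partitioned into a set $F$ of size $f$ and sets $A_1,\ldots,A_{2f}$ of size $j+1$, together with pairwise nonadjacent vertices $u_1,\ldots,u_{2f}$, where $u_i$ is joined to $A - A_i$. (Blocks are a variant of the example in \cite{CEK}.) An independent set meeting $A$ and every $(A-A_i)\cup\{u_i\}$ contains a vertex of $F$ or some $u_i$.

Take a clique $K$ of size $(2j+3)f$. For each $z \in K$ add two new blocks, join $z$ to both copies of $F$, and join every $u_i$ of the first block to every $u_h$ of the second. The resulting graph has $\omega = (2j+3)f$ and $\Delta = (2j+5)f$. The cliques $K$, $A$ and $(A-A_i)\cup\{u_i\}$ are maximal and have at least $\omega-j$ vertices. An independent set meeting all of them would contain a neighbor of each $z \in K$ in a copy of $F$, and so would miss $K$. Now let $f \to \infty$.
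\end{observation}

\section{Proof of The Main Lemma}

Throughout this section $G$, $k$, $m$, $s$, $b$, $\rho$ and $q$ are as in The Main Lemma.

\begin{PartialColorings}
A \emph{partial coloring} $\sigma$ is a proper coloring of some of the vertices of $G$ with colors from $\{1,\ldots,k\}$. Its set of uncolored vertices is $U(\sigma)$, and $\sigma$ is \emph{maximum} if $|U(\sigma)|$ is as small as possible. The \emph{label} of a colored vertex is its color. Each uncolored vertex has a label of its own, different from all colors and all other labels.
\end{PartialColorings}

\begin{Chains}
An ordered pair $(w,x)$ of adjacent vertices is a \emph{lonely edge} of $\sigma$ if $x$ is colored and no other neighbor of $w$ has color $\sigma(x)$. A \emph{chain} of length $\ell \geq 0$ is a sequence $p_0p_1\cdots p_\ell$ of vertices with distinct labels such that $p_0$ is uncolored and each $(p_{i-1},p_i)$ is a lonely edge. To \emph{shift} the chain is to replace $p_i$ by $p_{i-1}$ in the class of color $\sigma(p_i)$, for all $1 \leq i \leq \ell$ at once.
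\end{Chains}

A shift makes at most one exchange in each color class, and the entering vertex has no neighbor in that class except the leaving one. So the result is a partial coloring, with uncolored set $(U(\sigma) - \{p_0\}) \cup \{p_\ell\}$, and it is maximum if $\sigma$ is. For the same reason, two chains with no label in common can be shifted together. Note also that a lonely edge $(w,x)$ is determined by $w$ and $\sigma(x)$. Hence a chain is determined by its sequence of labels.

Two lemmas prepare the proof. The first is our source of cliques.

\begin{lem}\label{MergeLemma}
Let $u_0\cdots u_r$ and $u'_0\cdots u'_r$ be chains of a maximum partial coloring $\tau$. If $u_0 \neq u'_0$, $u_r = u'_r$ and $\tau(u_i) = \tau(u'_i)$ for $1 \leq i \leq r$, then $u_0$ and $u'_0$ are adjacent.
\end{lem}
\begin{proof}
Suppose they are not, and let $h \geq 1$ be least with $u_h = u'_h$. For each $i<h$ the vertices $u_i$ and $u'_i$ are distinct and nonadjacent; when $i \geq 1$ this is because they share a color. For all $1 \leq i \leq h$, replace $\{u_i,u'_i\}$ by $\{u_{i-1},u'_{i-1}\}$ in the class of color $\tau(u_i)$. The classes remain independent and pairwise disjoint. The class of color $\tau(u_h)$ gains a vertex and the others keep their sizes, so $\tau$ was not maximum.
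\end{proof}

The second says that the short chains starting in a set $Y$ cannot all be trapped in a small set, even when some lonely edges are forbidden.

\begin{lem}\label{EscapeLemma}
Let $\sigma$ be a maximum partial coloring and let $Y \subseteq U(\sigma)$ be nonempty. Let $Z$ be a set of vertices and $B$ a set of lonely edges with
\[|Z| \leq \frac{2\Delta|Y|}{m} \qquad\text{and}\qquad |B| \leq \frac{2s\Delta|Y|}{m}.\]
Then some chain of length between $1$ and $s$ starts in $Y$, ends outside $Z$ and uses no edge of $B$.
\end{lem}
\begin{proof}
Suppose there is no such chain. Call a lonely edge \emph{allowed} if it is not in $B$. Put $R_0 = Y$, and let $R_{i+1}$ consist of $Y$ and all vertices $x$ for which more than $2s$ different labels occur on
\[\{w \in R_i : (w,x) \text{ is an allowed lonely edge}\}.\]
By induction $R_0 \subseteq R_1 \subseteq \cdots$. Every vertex of $R_i - Y$ is colored.

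Consider a chain $P = p_0\cdots p_\ell$ with $\ell \leq s$ whose edges are all allowed. Call it \emph{good} if $p_i \in R_i$ for all $i \leq \ell$. Call it \emph{admissible} if $\ell \geq 1$ and $p_i \in R_i$ for all $i<\ell$. Good chains of positive length are admissible, and by our supposition every admissible chain ends in $Z$. The \emph{weight} of any chain is
\[\wt(p_0\cdots p_\ell) = \prod_{i=0}^{\ell-1}\frac{1}{q(p_i)}.\]
We will show that little weight arrives at any one vertex, while the total weight of the good chains grows geometrically with their length.

\medskip
\noindent\textbf{Claim 1.} \emph{Let $T$ be a set of $r$ colors, where $1 \leq r \leq s$. Let $W \subseteq R_{s-r}$ consist of one or two vertices whose labels are distinct and not in $T$. Then some maximum partial coloring leaves $W$ uncolored and has the same class as $\sigma$ for each color in $T$.}

\smallskip
Grow a sequence backwards from each vertex of $W$. If the current first vertex $x$ of a sequence lies in $R_i - Y$, with $i$ least, put in front of it a vertex $w \in R_{i-1}$ such that $(w,x)$ is lonely and the label of $w$ is neither in $T$ nor already on a sequence. Each sequence reaches $Y$ within $s-r$ steps. So at any step at most $r + 2(s-r+1) - 1 \leq 2s$ labels are excluded, and the definition of $R_i$ provides $w$. We obtain chains ending at the vertices of $W$, with no label in common and no color in $T$. Shifting them proves the claim.

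\medskip
\noindent\textbf{Claim 2.} \emph{For each vertex $x$, the admissible chains ending at $x$ have total weight at most $1$. Those among them whose next-to-last vertex has a prescribed label have total weight at most $1/b$.}

\smallskip
For a sequence $L$ of $r \geq 1$ labels, let $\mathcal{P}(L)$ be the set of admissible chains ending at $x$ whose last $r$ labels are $L$. Put
\[f(L) = \sum_{p_0\cdots p_\ell \in \mathcal{P}(L)} \wt(p_0\cdots p_{\ell-r+1}).\]
It suffices to prove $f(L) \leq 1$ for all $L$. Indeed, the case $r=1$ gives the first assertion, and the case $r=2$ gives the second because $q \geq b$.

We use downward induction on $r$. If $\mathcal{P}(L)$ is empty, as it is when $r>s+1$, then $f(L)=0$. So let $\mathcal{P}(L)$ be nonempty. If $L$ begins with the label of an uncolored vertex, then $L$ is the whole label sequence of each member of $\mathcal{P}(L)$. There is then just one member, and $f(L)=1$.

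Otherwise $L$ consists of $r \leq s$ distinct colors. Each $P = p_0\cdots p_\ell$ in $\mathcal{P}(L)$ then has a vertex $w_P = p_{\ell-r}$, which lies in $R_{s-r}$ and whose label is not in $L$. Let $a_1,\ldots,a_n$ be the different labels of the vertices $w_P$.

Suppose $w_P$ and $w_{P'}$ have different labels. By Claim 1, some maximum partial coloring $\tau$ leaves both uncolored and has the same class as $\sigma$ for each color in $L$. The final segments of $P$ and $P'$ starting at $w_P$ and $w_{P'}$ are chains of $\tau$. They have the same sequence of colors and both end at $x$, so $w_P$ and $w_{P'}$ are adjacent by Lemma \ref{MergeLemma}.

Choosing one vertex for each label now shows that every $w_P$ lies in a clique of size $n$, whence $q(w_P) \geq n$. Write $a_iL$ for $L$ with $a_i$ put in front. The induction hypothesis gives
\[f(L) \leq \frac1n\sum_{i=1}^n f(a_iL) \leq 1,\]
and the claim is proved.

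\medskip
\noindent\textbf{Claim 3.} \emph{If $P$ is a good chain of length less than $s$, then the chains obtained by appending one vertex to $P$ have total weight at least $(1+\rho)\wt(P)$.}

\smallskip
Let $P$ end at $w$, so $w \in R_{s-1}$. Every color $c$ other than the label of $w$ appears on $N(w)$. Otherwise we could apply Claim 1 with $T=\{c\}$ and $W=\{w\}$ and then color $w$ with $c$, enlarging a maximum partial coloring. So at least $k-1$ colors appear on $N(w)$. By (a), the number that appear exactly once is at least
\[2(k-1) - d(w) \geq (1+\rho)q(w) + s-1.\]
At most $s-1$ of these colors occur on $P$. Each of the others gives an extension of $P$ of weight $\wt(P)/q(w)$, which proves the claim.

\medskip
Call a chain \emph{lost} if it is not good but is obtained by appending one vertex to a good chain of length less than $s$. A lost chain either has its last edge in $B$ or is admissible. We bound the weight of each kind, over all lengths together.

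The good chains ending at a given vertex $w$ have total weight at most $1$. For colored $w$ this follows from Claim 2, and for uncolored $w$ only the chain of length $0$ can end there. So the lost chains with a given last edge $(w,x) \in B$ have total weight at most $1/q(w) \leq 1/b$.

Next fix a vertex $x$ at which some admissible lost chain ends; then $x \in Z$. Let $i+1$ be the greatest length of an admissible lost chain ending at $x$. Then $x \notin R_{i+1}$, and the next-to-last vertices of all these chains lie in $R_i$. Those vertices therefore carry at most $2s$ labels. By Claim 2, these chains have total weight at most $2s/b$.

Using (b), the total weight of all lost chains is at most
\[\frac{|B| + 2s|Z|}{b} \leq \frac{6s\Delta|Y|}{mb} \leq \frac{|Y|}{2}.\]
Let $g_\ell$ and $e_\ell$ be the total weights of the good and of the lost chains of length $\ell$. Then $g_0 = |Y|$, and Claim 3 gives $g_\ell \geq (1+\rho)g_{\ell-1} - e_\ell$ for $1 \leq \ell \leq s$. Hence
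\[g_\ell \geq (1+\rho)^\ell\left(|Y| - e_1 - \cdots - e_\ell\right) \geq (1+\rho)^\ell\,\frac{|Y|}{2}.\]
All good chains of positive length end in $Z$, so Claim 2 yields
\[\frac{|Y|}{2}\sum_{\ell=1}^s(1+\rho)^\ell \leq \sum_{\ell=1}^s g_\ell \leq |Z| \leq \frac{2\Delta|Y|}{m}.\]
This contradicts (c).
\end{proof}

\begin{proof}[Proof of The Main Lemma]
Consider the pairs $(\sigma,A)$ where $\sigma$ is a maximum partial coloring, $A \subseteq U(\sigma)$ and $G[A]$ is $2m$-colorable. Call such a pair a \emph{state} if $|A|$ is largest among all of them. If some state has $A = U(\sigma)$, then $\chi(G) \leq k+2m$. Suppose that none does.

Say that lonely edges $(w,x)$ and $(w',x')$ of $\sigma$ \emph{clash} if $x=x'$, or if $\sigma(x)=\sigma(x')$ and $w$ is adjacent to $w'$. A given lonely edge $(w,x)$ clashes with at most $2\Delta$ lonely edges: at most $\Delta$ end at $x$, and each neighbor $w'$ of $w$ starts at most one of the second type.

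Given a state $(\sigma,A)$ and chains $P_0,\ldots,P_t$ of $\sigma$ ending at $x_0,\ldots,x_t$, put
\[Y_{<i} = A \cap \bigcup_{h<i}N(x_h) \qquad\text{and}\qquad Y_i = (A \cap N(x_i)) - Y_{<i}.\]
We call $(\sigma,A,P_0,\ldots,P_t)$ a \emph{system} if $P_0$ is a single vertex $x_0 \in U(\sigma)-A$ and, for $1 \leq j \leq t$,
\begin{enumerate}
\item[(S1)] $P_j$ starts in $Y_{<j}$ and has length between $1$ and $s$;
\item[(S2)] $x_j$ has fewer than $m$ neighbors in $Y_{<j}$ and is adjacent to none of $x_0,\ldots,x_{j-1}$;
\item[(S3)] no edge of $P_j$ clashes with an edge of an earlier chain.
\end{enumerate}
Systems with $t=0$ exist. By (S3), no colored vertex lies on two chains of a system, so there are only finitely many systems. Among all of them, over all states, choose one whose \emph{signature} $(|Y_0|,\ldots,|Y_t|,\infty)$ is lexicographically least.

We first show that $|Y_j|>m$ for every $j$. Suppose $|Y_j| \leq m$. Then $x_j$ has at most $2m-1$ neighbors in $A$, so $G[A \cup \{x_j\}]$ is $2m$-colorable. For $j=0$ this contradicts the maximality of $|A|$. So $j \geq 1$, and $P_j$ starts at a vertex $y \in Y_i$ for some $i<j$. Let $\sigma'$ be obtained by shifting $P_j$, and put $A' = (A-\{y\}) \cup \{x_j\}$. As $x_j$ is colored in $\sigma$, we have $|A'|=|A|$. Thus $(\sigma',A')$ is a state, and $x_0 \in U(\sigma')-A'$.

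We check that $(\sigma',A',P_0,\ldots,P_i)$ is a system. Let $1 \leq h \leq i$. The chain $P_h$ starts in $Y_{<h}$, which does not contain $y$, and it shares no colored vertex with $P_j$. So its vertices keep their labels. If $(w,x)$ is an edge of $P_h$, then by (S3) the shift gives the color $\sigma(x)$ to no neighbor of $w$, so $(w,x)$ is still lonely. Hence $P_h$ is a chain of $\sigma'$, and (S3) persists. Since $x_j$ is adjacent to none of $x_0,\ldots,x_i$, passing from $A$ to $A'$ leaves $Y_0,\ldots,Y_{i-1}$ unchanged and turns $Y_i$ into $Y_i-\{y\}$. So (S1) and (S2) persist too. This system has a smaller signature than the chosen one, which is impossible.

Now put $Y = Y_0 \cup \cdots \cup Y_t$. The union is disjoint, so $t+1<|Y|/m$. Let $Z$ be the set of vertices that have at least $m$ neighbors in $Y$ or are adjacent to one of $x_0,\ldots,x_t$. Let $B$ be the set of lonely edges that clash with an edge of one of $P_1,\ldots,P_t$. Then
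\[|Z| \leq \frac{\Delta|Y|}{m} + (t+1)\Delta \leq \frac{2\Delta|Y|}{m} \qquad\text{and}\qquad |B| \leq 2\Delta st \leq \frac{2s\Delta|Y|}{m}.\]
Lemma \ref{EscapeLemma} supplies a chain $P_{t+1}$ satisfying (S1), (S2) and (S3). Adding it to the system puts the finite number $|Y_{t+1}|$ in the position of the signature that held $\infty$. The signature decreases, contrary to our choice.
\end{proof}

\section{Proofs of Theorems A, B and C}

It remains to choose the parameters. We use the inequality $1+\rho \geq 2^\rho$, valid for $0 \leq \rho \leq 1$.

\begin{proof}[Proof of Theorem A]
The bound is trivial for edgeless graphs, so let $\omega \geq 2$. Put $D = \Delta+1$, $\lambda = \log(4D/\omega)$ and $E = \sqrt{D\lambda}$. Then $2 \leq \lambda \leq \log(2D) \leq D$, and so $2 \leq \lambda \leq E$. Take
\[b = \max\{\omega,3E\}, \qquad \rho = \frac{3E}{b}, \qquad s = \left\lceil\frac{\lambda}{\rho}\right\rceil,\]
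\[m = \lceil 6E \rceil, \qquad k = \left\lceil \frac{\omega+D}{2}+4E \right\rceil.\]
Here $\rho \leq 1$, so $\lambda/\rho \geq 2$ and
\[s \leq \frac{3\lambda}{2\rho} = \frac{\lambda b}{2E} = \max\left\{\frac{\lambda\omega}{2E}, \frac{3\lambda}{2}\right\} \leq \frac{3E}{2}.\]
Every vertex has $q(v)=b$, so $(1+\rho)q(v)+s = b+3E+s \leq \omega+8E$. This gives (a). Condition (b) holds since $12s\Delta \leq 6\lambda bD/E = 6Eb \leq mb$. For (c), note that $(1+\rho)^s \geq 2^\lambda = 4D/\omega$, and therefore
\[m\sum_{\ell=1}^s(1+\rho)^\ell \geq m\,\frac{(1+\rho)^s-1}{\rho} \geq 6E\cdot\frac{3D}{\omega}\cdot\frac{b}{3E} \geq 6D > 4\Delta.\]
The Main Lemma now gives
\[\chi \leq k+2m \leq \frac{\omega+D}{2}+16E+3 \leq \frac{\omega+D}{2}+18E. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem B]
Fix $\varepsilon<\frac12$ and let $\Delta$ be large. We have
\[(1-\varepsilon)(\Delta+1)+\varepsilon\omega = \frac{\omega+\Delta+1}{2} + \left(\frac12-\varepsilon\right)(\Delta+1-\omega).\]
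The last term is nonnegative, so Reed's Theorem gives \eqref{Epsilon} when $\omega \geq (1-10^{-8})\Delta$. For smaller $\omega$ the last term is at least $(\frac12-\varepsilon)10^{-8}\Delta$. This exceeds the error term of Theorem A for large $\Delta$, so \eqref{Epsilon} holds again.

For the second statement, replace each vertex of a $5$-cycle by a clique of size $n$. This well-known graph has $\omega=2n$, $\Delta+1=3n$ and $\chi \geq \frac52 n$. The right side of \eqref{Epsilon} is $\lceil(3-\varepsilon)n\rceil$, which is less than $\frac52 n$ when $\varepsilon>\frac12$ and $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem C]
Put $\gamma = \max_v \frac{\omega(v)+d(v)+1}{2}$, $\lambda = \log\Delta$ and $E = (\Delta^2\lambda)^{1/3}$. Then $\lambda \geq 1$ and $1 \leq E \leq \Delta$. Take
\[b=E, \qquad \rho=\frac{E}{\Delta}, \qquad s=\left\lceil\frac{\lambda}{\rho}\right\rceil, \qquad m=\lceil 24E\rceil, \qquad k=\lceil\gamma+3E\rceil.\]
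Then $s \leq 2\lambda/\rho = 2E^2/\Delta \leq 2E$. From $q(v) \leq \omega(v)+E$ and $q(v) \leq 2\Delta$ we get $(1+\rho)q(v)+s \leq \omega(v)+5E$, which gives (a). Condition (b) holds since $12s\Delta \leq 24E^2 \leq mb$. Condition (c) holds since $m>4$ and $(1+\rho)^s \geq 2^\lambda = \Delta$. By The Main Lemma,
\[\chi \leq k+2m \leq \gamma+51E+3 \leq \gamma+54E. \qedhere\]
\end{proof}

\end{document}
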